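\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\nn}{\mathbf n}
\newcommand{\ee}{\mathbf e}
\newcommand{\Er}{\mathcal E}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Backward Uniqueness through Type I Singularities]{Backward Uniqueness of Mean Curvature Flow through Type I Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Daniels-Holgate and Hershkovits conjectured that the mean curvature flow of a closed connected surface in $\R^3$ is determined by any time slice before extinction, even after singularities have occurred. We prove this for flows whose singularities are of Type I, with no assumption on the tangent flows or on the singular set. A small piece of one slice suffices, and the same holds for mean convex hypersurfaces in every dimension. The main step is to continue the flow, near a regular point of a singular time, to a sector of complex times with opening greater than $\pi$.
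\end{abstract}

\maketitle

\section{Introduction}

A family of hypersurfaces $M_t\subset\R^{n+1}$, $n\ge2$, is a mean curvature flow if it moves with velocity
\begin{equation}
\label{MCF}
\partial_t x=-H\nn,
\end{equation}
where $\nn$ is a unit normal and $H=\operatorname{div}\nn$. A closed hypersurface evolves smoothly until a first singular time. It can be continued by its outermost flow, the boundary of the level set flow of the region it encloses; see \cite{HW}. Parts of the hypersurface may pinch off and disappear along the way, and one may ask whether the part that remains still determines them.

Throughout, a closed hypersurface is smooth, compact, embedded and without boundary, $A$ is the second fundamental form, and $\Hn$ is the Hausdorff measure. A point of a flow is regular if the flow is smooth in a space-time neighborhood of it. A singular time $T$ is of Type I if, for some $\delta>0$ and $C>0$, the flow is smooth for $T-\delta<t<T$ and
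\begin{equation}
\label{TypeI}
\sup_{M_t}\abs{A}\le C(T-t)^{-1/2}.
\end{equation}
Our main result is the following.

\begin{thm}
\label{MainThm}
Let $M_t$ and $\tilde M_t$ be the outermost flows of closed connected hypersurfaces $M_0$ and $\tilde M_0$ in $\R^{n+1}$. Assume that $n=2$, or that $H>0$ on $M_0$ and $\tilde M_0$. Let $t_0>0$, and suppose that every singular time of either flow in $(0,t_0]$ is of Type I. If $M_{t_0}\cap\tilde M_{t_0}$ contains a nonempty piece of a smooth hypersurface, then $M_0=\tilde M_0$.
\end{thm}

Theorem \ref{MainThm} addresses the following conjecture of Daniels-Holgate and Hershkovits (Conjecture 1 of \cite{DH}).

\begin{conj}
\label{DHConj}
Let $M_t$ and $\tilde M_t$ be the outermost flows of closed connected surfaces in $\R^3$. If $M_{t_0}=\tilde M_{t_0}$ at a time $t_0$ strictly before the extinction of $M_t$, then $M_t=\tilde M_t$ for all $t\in[0,t_0]$.
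\end{conj}

For smooth flows, backward uniqueness is due to Huang, \cite{Hu}. The first results for singular flows concern self-shrinkers. Wang proved that a self-shrinking end is determined by its asymptotic cone, \cite{W1}, and treated ends that are cylindrical to infinite order in \cite{W2}. Building on \cite{W1}, Daniels-Holgate and Hershkovits, \cite{DH}, showed that two closed flows with the same slice at the first singular time coincide, provided all their singularities are asymptotically conical. With Sz\'ekelyhidi, \cite{DHS}, they later proved a uniqueness theorem for the conjugate linearized equation along a flow coming out of nondegenerate cylindrical singularities. These results depend on a precise description of an isolated singularity or of an end.

Theorem \ref{MainThm} needs no such description. The cylindrical singularities may be degenerate or non-isolated, and there may be infinitely many singular times. The tangent flows may have cylindrical ends, so we do not rely on Ilmanen's conjecture that only the cylinder has one. Since only a piece of a slice is prescribed, components that vanished before $t_0$ are recovered as well. We do not treat Type II singularities, such as the degenerate neckpinches of Angenent and Vel\'azquez, \cite{AV}. For flows with such singularities, Conjecture \ref{DHConj} is not settled here.

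We now outline the proof, which uses a decay estimate found in \cite{W1}. Wang regards two self-shrinking ends with the same cone as flows that stay smooth up to the singular time $T$ and agree at that time. This agreement forces their difference to decay like $e^{-c/s}$, where $s=T-t$, although nothing is known at the boundary of the ends. A Carleman inequality in the style of \cite{ESS} then shows that the difference vanishes. On a closed flow, the Gaussian decay still holds near a regular point, but there is no unbounded end on which to take the second step. In \cite{DH}, the decay is carried into the singularity by comparing the two flows there. We never compare the flows near their singularities. Instead, we prove the following statement about each flow separately.

\begin{thm}
\label{SectorThm}
Let $M_t$, $T-\delta\le t<T$, be a smooth flow of closed connected hypersurfaces satisfying \eqref{TypeI}, with $n=2$ or $H>0$. Suppose that, in some open subset of $\R^{n+1}$, $M_{T-s}$ is the graph of $f(\cdot,s)$ over a disk, where $f$ is smooth up to $s=0$. Then there is $s_1>0$ such that, for all $x$ near the center of the disk, $f(x,\cdot)$ extends to a bounded holomorphic function on
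\begin{equation}
\label{Sector}
\{s\in\C:\ 0<\abs{s}<s_1,\ \abs{\arg s}<2\}.
\end{equation}
\end{thm}

This sector has opening $4>\pi$. By the Phragm\'en--Lindel\"of principle, no nonzero bounded holomorphic function on it decays like $e^{-c/s}$ along the real axis.

To prove Theorem \ref{SectorThm}, we solve the flow along spirals in the complex $s$-plane. Planes and cylinders have explicit continuations. The difficulty lies at the finitely many points where the flow is modeled on another self-shrinker $\Sigma$. The family $\sqrt s\,\Sigma$ is a solution for all complex $s$, but it turns the whole end of $\Sigma$ into the complex domain, while the surrounding flow stays nearly real. To join the two, we use the correspondence between an end and its flow, which also appears in \cite{W1}. By self-similarity, a sector of analyticity in time is also a sector of analyticity in the radial variable. Solving the flow on a radially turned copy of the end then enlarges the sector by a fixed factor, and we iterate (Proposition \ref{EndProp}).

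Several of the tools are borrowed. Passing a blow-up time through the complex plane goes back to Masuda, \cite{Ma}, for a semilinear heat equation, and time analyticity was used for unique continuation by Yosida, \cite{Yo}. We obtain analyticity from holomorphic dependence on a parameter, as in \cite{An}. The turning of the end is a form of exterior complex scaling, \cite{Si}.

We record two consequences. An outermost flow in $\R^3$ is the support of a Brakke flow, so its slices have positive area before extinction. Their singular sets have zero area by \cite{BK}, so each such slice contains a smooth piece. Hence:

\begin{cor}
Conjecture \ref{DHConj} holds whenever the singular times of both flows in $(0,t_0]$ are of Type I.
\end{cor}

Generic flows in $\R^3$ satisfy this hypothesis, by \cite{DHS} and \cite{SX}. Applying Theorem \ref{MainThm} to a flow and its image under an isometry, we also see that no symmetry can be gained, even locally.

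\begin{cor}
Let $M_t$ satisfy the hypotheses of Theorem \ref{MainThm}. If an isometry of $\R^{n+1}$ maps a nonempty smooth piece of $M_{t_0}$ into $M_{t_0}$, then it maps $M_0$ onto itself.
\end{cor}

\section{Notations and Auxiliary Lemmas}

In this section, we describe Type I flows at the parabolic scale, set up the flow in complex time, and construct approximate solutions. Until the last proof of the paper we use the backward time $s=T-t$, and $M_s$ denotes the slice at time $T-s$. Thus $\partial_sx=H\nn$. We take $A=\nabla\nn$, and write $I_\alpha$ for the segment from $-i\alpha$ to $i\alpha$ in $\C$.

A \emph{model flow} is a static hyperplane, or a round cylinder $S^k(\rho)\times\R^{n-k}$ in any position with $1\le k<n$ and
\[
\rho^2=2ks+\rho_0^2,\qquad \rho_0\ge0.
\]
On a model flow, $0\le 2s\abs{A}^2\le1$. We call a smooth flow $\{M_s\}_{0<s\le s_0}$ of closed connected hypersurfaces \emph{admissible} if there is a finite set $K\subset\R^{n+1}$ such that:
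\begin{itemize}
\item[(A1)] $\abs{A}\le Cs^{-1/2}$;
\item[(A2)] if $s_i\to0$, $p_i\in M_{s_i}$ and $\operatorname{dist}(p_i,K)/\sqrt{s_i}\to\infty$, then the flows $s_i^{-1/2}(M_{s_is}-p_i)$ subconverge smoothly on $\{s>0\}$ to a model flow;
\item[(A3)] every tangent flow at a point of $K$ is $\sqrt s\,\Sigma$, for a smooth embedded self-shrinker $\Sigma$ of multiplicity one.
\end{itemize}
By (A1) and interior estimates, $\abs{\nabla^kA}\le C_ks^{-(k+1)/2}$ for small $s$. Points near which the flow is smooth up to $s=0$ may be removed from $K$, and we assume this done.

\begin{lem}
\label{StructLem}
Let $\{M_s\}$ be a flow of closed connected hypersurfaces that satisfies (A1) and whose diameter is bounded below. If $n=2$ or $H>0$, then it is admissible.
\end{lem}

\begin{proof}
By (A1), the flows in (A2) subconverge to a smooth flow $\mathcal L$ on $\{s>0\}$ with $\abs{A}\le Cs^{-1/2}$. It has no compact component, since $M_s$ is connected and its diameter is bounded below.

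If $H>0$, take $K=\emptyset$. Then $\mathcal L$ is convex and has multiplicity one; see \cite{Wh1,Wh2} and \cite{HK}. By Lynch's theorem, \cite{Ly}, a convex ancient solution with this curvature bound is planar, cylindrical or spherical. So $\mathcal L$ is a model flow.

If $n=2$, we use three results of Bamler and Kleiner (Theorems 1.2, 1.9 and 1.10 of \cite{BK}). First, every blow-up limit has multiplicity one, which gives (A3). Second, only finitely many points have a tangent flow other than a plane, a sphere or a cylinder. Let $K$ consist of those at $s=0$. Third, the self-shrinker of any tangent flow has finitely many ends. Each is smoothly asymptotic to a regular cone or to a round cylinder, and the corresponding curves and points of the unit sphere are pairwise disjoint.

We claim that the entropy of $\mathcal L$ is at most the entropy $\lambda$ of the cylinder. We may assume $p_i\to x$. If $x\notin K$, the Gaussian density at $x$ is at most $\lambda$, and the claim follows from the monotonicity formula. If $x\in K$, dilate about $x$ by $1/\abs{p_i-x}$. A subsequence converges to a tangent flow $\sqrt s\,\Sigma$, and the space-time points $(p_i,s_i)$ converge to $(\omega,0)$ with $\abs{\omega}=1$. By the description of the ends, the Gaussian density of $\sqrt s\,\Sigma$ at $(\omega,0)$ is at most $\lambda$. The claim again follows from monotonicity.

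By \cite{CHH}, an ancient flow in $\R^3$ with entropy at most $\lambda$ is a plane, a sphere, a cylinder, an ancient oval or a bowl soliton. Spheres and ovals are compact, and the bowl violates $\abs{A}\le Cs^{-1/2}$ as $s\to\infty$. So $\mathcal L$ is a model flow.
\end{proof}

Next, we introduce complex time. Let $M_s$ be a complete flow, defined for $s$ near $[e^{-2},1]$, with $A$ and all its derivatives bounded. We parametrize $M_{e^{-\tau}}$ by
\[
F:M\times[0,2]\to\R^{n+1},\qquad \partial_\tau F=-e^{-\tau}H\nn.
\]
The symbols $\nabla$, $A$, $H$, $\nn$ and all norms refer to this real flow. We also fix a real unit vector field $\ee$ along $F$, which is $\nn$ unless we say otherwise. For $\zeta\in\C$, consider the path
\begin{equation}
\label{Path}
s_\zeta(\tau)=e^{-\tau+\zeta\tau/2},\qquad \dot s_\zeta=-(1-\zeta/2)s_\zeta,\qquad 0\le\tau\le2.
\end{equation}
It runs from $1$ to $e^{-2+\zeta}$.

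Let $X:M\times[0,2]\to\C^{n+1}$, and let the dot denote the complex bilinear product. In an orthonormal frame, put $g_{ij}=\nabla_iX\cdot\nabla_jX$, and let $N$ be the cross product of $\nabla_1X,\dots,\nabla_nX$. Where $\det g\ne0$ and $\ee\cdot N\ne0$, define
\begin{equation}
\label{Err}
\Er_\zeta(X)=\frac{\left(\partial_\tau X+\dot s_\zeta\,g^{ij}\nabla^2_{ij}X\right)\cdot N}{\ee\cdot N}.
\end{equation}
For real $X$ and real $\zeta$ near $0$, the equation $\Er_\zeta(X)=0$ says that the images of $X(\cdot,\tau)$ form a mean curvature flow with backward time $s_\zeta(\tau)$. If $X_\zeta$ is holomorphic in $\zeta$, so is $\Er_\zeta(X_\zeta)$. It therefore vanishes identically on a connected set of parameters as soon as it vanishes for real $\zeta$ near $0$.

\begin{lem}
\label{PertLem}
Let $U\subset\C$ be a bounded convex neighborhood of $0$. Let $X_\zeta$, $\zeta\in U$, be smooth maps, holomorphic in $\zeta$, with $X_0=F$. Suppose that, uniformly in $\zeta$,
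\begin{itemize}
\item[(a)] each space-time derivative of positive order of $F$, $\ee$ and $X_\zeta$ is bounded;
\item[(b)] for some $c_0>0$ and all real covectors $\eta$,
\[
\abs{\det g}\ge c_0,\qquad\abs{\ee\cdot N}\ge c_0,\qquad \operatorname{Re}\left(-\dot s_\zeta\,g^{ij}\eta_i\eta_j\right)\ge c_0\abs{\eta}^2.
\]
\end{itemize}
There is $\eps_0>0$, depending only on these bounds, with the following property. If $\abs{\Er_\zeta(X_\zeta)}\le\eps_0$, then there are functions $v_\zeta$, holomorphic in $\zeta$ and with all derivatives bounded, such that
\[
\Er_\zeta(X_\zeta+v_\zeta\ee)=0,\qquad v_\zeta(\cdot,0)=0,\qquad\abs{v_\zeta}\le1.
\]
Moreover:
\begin{itemize}
\item[(i)] If $\Er_\zeta(X_\zeta)\to0$ at infinity uniformly in $\zeta$, then so do $v_\zeta$ and its derivatives.
\item[(ii)] Suppose that $X_\zeta-F$ is bounded and that, for real $\zeta$ near $0$, $X_\zeta$ is real and $X_\zeta(\cdot,0)$ takes values in $M_1$. Then, for real $\zeta$ near $0$, the point $(X_\zeta+v_\zeta\ee)(p,\tau)$ lies on the sheet of $M_{s_\zeta(\tau)}$ near $F(p,\tau)$.
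\end{itemize}
\end{lem}

\begin{proof}
Let $\norm{\cdot}_0$ and $\norm{\cdot}_2$ be the parabolic H\"older norms $C^{1/2,1/4}$ and $C^{5/2,5/4}$ on $M\times[0,2]$. The quantities $g^{ij}$ and $N/(\ee\cdot N)$ of $X_\zeta+v\ee$ are rational functions of $(v,\nabla v)$. By (a) and (b), they have no poles in a fixed neighborhood of zero. Hence
\[
\Er_\zeta(X_\zeta+v\ee)=\Er_\zeta(X_\zeta)+L_\zeta v+Q_\zeta(v),
\]
where
\[
L_\zeta v=\partial_\tau v+\dot s_\zeta\,g^{ij}\nabla^2_{ij}v+b^i\nabla_iv+b^0v.
\]
The coefficients of $L_\zeta$ and their derivatives are bounded. Also $Q_\zeta(0)=0$ and, for small $v$ and $v'$,
\[
\norm{Q_\zeta(v)-Q_\zeta(v')}_0\le C\left(\norm{v}_2+\norm{v'}_2\right)\norm{v-v'}_2.
\]

By (b), $L_\zeta$ is uniformly parabolic as a system for $\operatorname{Re}v$ and $\operatorname{Im}v$. Schauder theory on manifolds of bounded geometry (see \cite{Am}) shows that $L_\zeta v=h$, $v(\cdot,0)=0$ has a unique solution, and that $\norm{v}_2\le C\norm{h}_0$. The constant depends only on the bounds in (a) and (b). By interpolation, $\norm{\Er_\zeta(X_\zeta)}_0$ is small when $\eps_0$ is. So
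\[
v\mapsto-L_\zeta^{-1}\left(\Er_\zeta(X_\zeta)+Q_\zeta(v)\right)
\]
is a contraction of a fixed small ball, and we let $v_\zeta$ be its fixed point. The iterates starting from $0$ are holomorphic in $\zeta$ and converge uniformly, so $v_\zeta$ is holomorphic. The higher order Schauder estimates bound its derivatives.

For (i), take a sequence of parameters and of points tending to infinity, and pass to a pointed limit after subtracting constants from $F$ and $X_\zeta$. The limit problem satisfies (a) and (b) and has zero error. Its only solution in the small ball is $0$. Hence $v_\zeta$ converges to $0$, smoothly by the derivative bounds.

For (ii), the Cauchy estimates show that $X_\zeta-F$ and its derivatives are $O(\abs{\zeta})$. So, for small real $\zeta$, the line $X_\zeta(p,\tau)+\R\ee$ meets the sheet of $M_{s_\zeta(\tau)}$ near $F(p,\tau)$ at a unique nearby point $X_\zeta+\hat v\ee$. We have $\norm{\hat v}_2=O(\abs{\zeta})$, $\hat v(\cdot,0)=0$ and $\Er_\zeta(X_\zeta+\hat v\ee)=0$. By uniqueness of the fixed point, $\hat v=v_\zeta$.
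\end{proof}

We now continue the model flows explicitly. Along any flow $F$, define
\begin{equation}
\label{W0}
w^0(\xi)=w^0(p,\tau,\xi)=\frac{2Hd}{1+\sqrt{1+2\abs{A}^2d}},\qquad d=e^{-\tau}(e^\xi-1),
\end{equation}
with the principal square root. Note that $w^0(0)=0$. If we put $\theta=2e^{-\tau}\abs{A}^2$, the radicand equals $1-\theta+\theta e^\xi$. For $\theta$ near $[0,1]$ and $\xi$ near $I_2$, it stays away from $(-\infty,0]$, so $w^0$ is holomorphic there. On a hyperplane $w^0=0$. On a cylinder of radius $\rho$, with the outward normal,
\begin{equation}
\label{Radius}
(\rho+w^0)^2=\rho^2\left(1-\theta+\theta e^\xi\right)=\rho^2+2kd.
\end{equation}

\begin{lem}
\label{ModelLem}
Let $F$ be a model flow and $\omega$ a unit vector along which it is translation invariant. For real constants $m$ and $c$ with $\abs{c}\le1/25$, put $\xi=\zeta(\tau/2-m)$ and
\begin{equation}
\label{ModelMap}
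X_\zeta=e^{\zeta m/2}\left(F+\tfrac12\zeta c\la F,\omega\ra\omega+w^0(\xi)\nn\right).
\end{equation}
There is a fixed neighborhood $U_0$ of $I_2$ such that the following holds for $\zeta\in U_0$, $0\le m\le1$, and all $\tau$ with $-1/4\le\tau/2-m\le1$. Condition (b) holds with a fixed $c_0$, and $\Er_\zeta(X_\zeta)=0$.
\end{lem}

\begin{proof}
Use a principal frame containing $\omega$. Then $N$ is parallel to $\nn$, and $g$ is diagonal. Each diagonal entry is $e^{\zeta m}$ times one of
\[
1,\qquad(1+\zeta c/2)^2,\qquad1-\theta+\theta e^\xi,
\]
where $\theta\in[0,1]$. By \eqref{Path}, $-\dot s_\zeta e^{-\zeta m}=e^{-\tau}(1-\zeta/2)e^\xi$.

Let $\zeta=ia$ with $0\le a\le2$. The number $1-\theta+\theta e^\xi$ lies on the chord from $1$ to $e^\xi$. So its modulus is at least $\cos1$, and its argument lies between $0$ and $\operatorname{Im}\xi$. Also $\operatorname{Im}\xi\in[-a/4,a]$ and $\abs{\arg(1+\zeta c/2)^2}\le2/25$. Hence the diagonal entries of $-\dot s_\zeta g^{-1}$ have arguments between
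\[
-\frac a4-\arctan\frac a2-\frac2{25}>-1.4\qquad\text{and}\qquad a-\arctan\frac a2+\frac2{25}<1.4.
\]
As $1.4<\pi/2$, condition (b) holds. The case $a<0$ follows by conjugation, and nearby $\zeta$ by continuity.

For real $\zeta$, the image of $X_\zeta$ is a fixed hyperplane, or a cylinder with a fixed axis. In the second case its squared radius is $2ks_\zeta(\tau)+e^{\zeta m}\rho_0^2$, by \eqref{Radius}. Thus $\Er_\zeta(X_\zeta)=0$ for real $\zeta$ near $0$, and hence for all $\zeta$.
\end{proof}

Finally, let $\Sigma$ be one of the self-shrinkers in (A3), let $F$ parametrize $\sqrt s\,\Sigma$, and put $r=\abs{F}$. By (A1), the curvature and its derivatives are bounded. By (A2) and a diagonal argument, every pointed limit of $F$ at infinity is a model flow. The self-shrinker equation gives
\begin{equation}
\label{Shrinker}
\la F,\nn\ra=2e^{-\tau}H,\qquad A(F^T)=2e^{-\tau}\nabla H.
\end{equation}
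Both right hand sides are bounded. So, in any such limit, $F/r$ converges to a direction $\omega$ along which the model is translation invariant.

Fix a smooth nondecreasing function $\psi$ with $\psi=0$ on $(-\infty,0]$, $\psi=1$ on $[1,\infty)$ and $\psi'\le2$. Let $\psi_R=\psi\left(\frac1{50}\log(r/R)\right)$. For $\kappa\in\{0,1/4\}$ and $R_1\ge e^{50}R_0$, set
\begin{equation}
\label{Contour}
m=(1-\psi_{R_0})\frac\tau2+\kappa(\psi_{R_0}-\psi_{R_1}),\qquad\xi=\zeta\left(\frac\tau2-m\right).
\end{equation}
Then $0\le m\le1$, $-1/4\le\tau/2-m\le1$ and $\abs{r\partial_rm}\le1/25$. Also $\xi=0$ for $r\le R_0$, and $m$ depends only on $r$ for $r\ge e^{50}R_0$. Our approximate solutions have the form
\begin{equation}
\label{Ansatz}
X_\zeta=e^{\zeta m/2}\left(F+\left(w^0(\xi)+E_\zeta\right)\nn\right).
\end{equation}

\begin{lem}
\label{AnsatzLem}
Let $U\subset U_0$ be a sufficiently thin convex neighborhood of $I_\alpha$, where $\alpha\le2$. Suppose that $E_\zeta$, $\zeta\in U$, is holomorphic in $\zeta$ and vanishes when $r\le R_0$ or $\zeta=0$. Suppose also that $E_\zeta$ and each of its space-time derivatives are bounded, and tend to $0$ as $r\to\infty$, uniformly in $\zeta$, $R_0$ and $R_1$. If $R_0$ is fixed large enough, then \eqref{Ansatz} satisfies (a) and (b) with bounds independent of $R_1$. Moreover, $\Er_\zeta(X_\zeta)\to0$ as $r\to\infty$, uniformly in $\zeta$ and $R_1$.
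\end{lem}

\begin{proof}
For $r\le R_0$ we have $X_\zeta=e^{\zeta\tau/4}F$. There $-\dot s_\zeta g^{ij}=e^{-\tau}(1-\zeta/2)\delta^{ij}$, and (b) is clear.

By \eqref{Shrinker}, $\nabla^2r^2$ and $\partial_\tau r^2$ are bounded together with their derivatives. Hence $\partial_\tau r$, and all derivatives of $r$ of order at least two, are $O(1/r)$. It follows that $\nabla m=O(1/r)$ and that the higher spatial derivatives of $m$ are $O(1/r^2)$. Where $r\ge e^{50}R_0$, the derivatives of $m$ involving $\tau$ are $O(1/r^2)$ too. These bounds are uniform in $R_0$ and $R_1$. Together with the compactness of $\{r\le e^{50}R_0\}$, they give (a), with bounds that depend on $R_0$ but not on $R_1$.

Now take any sequence of points with $r\to\infty$, allowing $R_0$, $R_1$, $\tau$ and $\zeta$ to vary. After passing to a subsequence and translating, $F$ converges to a model flow, $F/r\to\omega$, and the values of $m$ and $r\partial_rm$ converge to constants, again denoted by $m$ and $c$. We have
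\[
\nabla\left(e^{\zeta m/2}F\right)=e^{\zeta m/2}\left(\nabla F+\tfrac12\zeta\,(r\partial_rm)\,\nabla r\otimes\frac Fr\right).
\]
So the spatial derivatives of $X_\zeta$ converge to those of \eqref{ModelMap}. By Lemma \ref{ModelLem}, condition (b) therefore holds on $\{r\ge R_0\}$ once $R_0$ is large.

With $R_0$ now fixed, such a sequence eventually lies in $\{r>e^{50}R_0\}$, where $r\,\partial_\tau m=O(1/r)$. Then the time derivative of $X_\zeta$ also converges to that of \eqref{ModelMap}. Hence $\Er_\zeta(X_\zeta)\to0$, by Lemma \ref{ModelLem}.
\end{proof}

\section{Proof of Theorem \ref{MainThm}}

We first continue the ends of a self-shrinker $\Sigma$ as in (A3). For real $\xi$ near $0$, write $e^{\xi/2}\Sigma$ as the normal graph of a function $w(y,\xi)$ over $\Sigma$. We say that $\alpha\in(0,2]$ is \emph{attained} if there are $R>0$ and a symmetric convex neighborhood $U$ of $I_\alpha$ such that:
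\begin{itemize}
\item $w$ extends smoothly to $\{y\in\Sigma:\abs{y}>R\}\times U$, holomorphically in $\xi$;
\item $w-w^0$ and its derivatives in $y$ tend to $0$ as $\abs{y}\to\infty$, uniformly on $U$.
\end{itemize}
Here $w^0$ is taken at $\tau=0$. Given such an extension, we transfer it to the flow by scaling:
\[
w(\xi)=w(p,\tau,\xi)=e^{-\tau/2}\,w\left(e^{\tau/2}F(p,\tau),\xi\right).
\]
For real $\xi$ near $0$, this function satisfies
\begin{equation}
\label{OnFlow}
F+w(\xi)\nn\in e^{(\xi-\tau)/2}\Sigma.
\end{equation}

\begin{lem}
\label{TimeLem}
Suppose that $\alpha$ is attained. After shrinking $U$, all derivatives of $w-w^0$ in $(p,\tau,\xi)$ tend to $0$ as $r\to\infty$, uniformly in $\tau$ and $\xi$.
\end{lem}

\begin{proof}
By scaling and the Cauchy estimates, only the derivatives in $\tau$ need an argument. For real $\xi$ near $0$, \eqref{OnFlow} shows that $(\partial_\tau+\partial_\xi)(F+w\nn)$ is tangent to the graph. A normal to the graph is $\nn-(I+wA)^{-1}\nabla w$, and $\partial_\tau\nn=e^{-\tau}\nabla H$. Therefore
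\begin{equation}
\label{WEqn}
\partial_\tau w+\partial_\xi w=e^{-\tau}H+e^{-\tau}w\,\nabla H\cdot(I+wA)^{-1}\nabla w.
\end{equation}
By \eqref{Radius}, the inverse of $I+wA$ is bounded for large $r$ and $\xi\in U$. So \eqref{WEqn} holds on all of $U$, by analytic continuation. Differentiating it repeatedly, we bound every derivative of $w$. Those of $w^0$ are bounded as well, and $w-w^0\to0$. The lemma follows by interpolation.
\end{proof}

Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $[-3/4,3/4]$ and with support in $[-4/5,4/5]$. The next proposition is the central step.

\begin{prop}
\label{EndProp}
The value $\alpha=2$ is attained.
\end{prop}

\begin{proof}
We begin with an observation. Suppose that a family $X_\zeta$, defined for $\zeta$ near $I_\alpha$, satisfies all the hypotheses of Lemma \ref{PertLem}, including those in (i) and (ii). Suppose also that
\[
X_\zeta(\cdot,2)=F+w^0(\zeta)\nn\qquad\text{for large }r.
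\]
Then $\alpha$ is attained. Indeed, at the point $y=eF(p,2)$ of $\Sigma$, consider
\[
e\left(w^0(p,2,\zeta)+v_\zeta(p,2)\right).
\]
This is holomorphic in $\zeta$. By (ii), it equals $w(y,\zeta)$ for real $\zeta$ near $0$. By (i) and the scale invariance of \eqref{W0}, it differs from $w^0(y,0,\zeta)$ by a function that decays with all its derivatives.

We first show that some $\alpha>0$ is attained. Take $X_\zeta=F+w^0(\zeta\tau/2)\nn$ for $\zeta$ in a small disk. Then $X_\zeta-F$ and its derivatives are $O(\abs{\zeta})$. So (a) and (b) hold, and $\Er_\zeta(X_\zeta)=O(\abs{\zeta})$. The error tends to $0$ at infinity, by Lemma \ref{ModelLem} with $m=c=0$. Since $X_\zeta(\cdot,0)=F(\cdot,0)$, the observation applies.

It now suffices to show that, if $\alpha$ is attained, then so is $\alpha'=\min\{5\alpha/4,2\}$. Use \eqref{Contour} and \eqref{Ansatz} with $\kappa=1/4$ and
\[
E_\zeta=\chi(\tau/2-m)\,\left(w(\xi)-w^0(\xi)\right),
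\]
extended by zero to $\{r\le R_0\}$. On the support of the cutoff, $\abs{\tau/2-m}\le4/5$. So $\xi$ lies in the domain of $w$ when $\zeta$ is in a thin neighborhood of $I_{\alpha'}$. By Lemma \ref{TimeLem}, the hypotheses of Lemma \ref{AnsatzLem} hold. Fix $R_0$ as in that lemma. This fixes the bounds in (a) and (b), and hence the number $\eps_0$ of Lemma \ref{PertLem}, independently of $R_1$.

For $r\le R_1$, we have $\tau/2-m=\psi_{R_0}(\tau/2-1/4)\in[-1/4,3/4]$. For $\tau=0$ and any $r$, we have $\tau/2-m\in[-1/4,0]$. In both cases the cutoff equals $1$. By \eqref{OnFlow}, for real $\zeta$ near $0$, we then have
\begin{equation}
\label{Exact}
X_\zeta=e^{\zeta m/2}\left(F+w(\xi)\nn\right)\in e^{(\zeta m+\xi-\tau)/2}\Sigma=\sqrt{s_\zeta(\tau)}\,\Sigma.
\end{equation}
Hence $\Er_\zeta(X_\zeta)=0$ on $\{r<R_1\}$, first for such $\zeta$ and then for all $\zeta$. By Lemma \ref{AnsatzLem}, we can choose $R_1$ so large that $\abs{\Er_\zeta(X_\zeta)}\le\eps_0$ on $\{r\ge R_1\}$, and the error tends to $0$ at infinity.

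At $\tau=0$, \eqref{Exact} gives the initial condition required in (ii). The difference $X_\zeta-F$ is bounded because $m$ has compact support. Finally, at $\tau=2$ and for $r\ge e^{50}R_1$, we have $m=0$ and $\chi(1)=0$, so $X_\zeta=F+w^0(\zeta)\nn$. By the observation, $\alpha'$ is attained.
\end{proof}

We now pass to the closed flow. In view of Lemma \ref{StructLem}, the next proposition contains Theorem \ref{SectorThm}. We write $D_\rho$ for the disk of radius $\rho$ about the origin of $\R^n$.

\begin{prop}
\label{SectorProp}
Let $\{M_s\}$ be admissible. Suppose that, in some open set, $M_s$ is the graph of $f(\cdot,s)$, where $f$ is smooth on $\bar D_{3\rho}\times[0,s_0]$. Then there is $s_1>0$ such that, for each $x\in D_\rho$, $f(x,\cdot)$ extends to a bounded holomorphic function on the sector \eqref{Sector}.
\end{prop}

\begin{proof}
We claim that the following holds for all small $\sigma>0$. For every $x\in D_\rho$, the function $\zeta\mapsto f(x,\sigma e^{-2+\zeta})$ extends holomorphically from a real neighborhood of $0$ to a rectangle containing $I_2$, where it is bounded by $1+\sup\abs{f}$.

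The claim implies the proposition. In the variable $\log s$, the rectangles cover the half-strip corresponding to \eqref{Sector}. We take them symmetric about the real axis, and so thin that each extension equals $f$ on the real part of its rectangle. Two of them that intersect do so in a rectangle meeting the real axis, so the two extensions agree there.

Suppose that the claim fails along a sequence $\sigma_i\to0$. Let $F_i$ parametrize the rescaled flow $\sigma_i^{-1/2}M_{\sigma_is}$. The rescaled points of $K$ move infinitely far from one another and from the graph over $D_{2\rho}$. After passing to a subsequence, the flows converge smoothly around each of these points to a flow $\sqrt s\,\Sigma$ as in (A3).

Before rescaling, fix a smooth unit field $\ee$ along the flow that is uniformly transversal to it. We choose it equal to the vertical vector $\ee_{n+1}$ on the graph over $D_\rho$, and equal to $\nn$ off the graph over $D_{2\rho}$.

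For each of the finitely many $\Sigma$, let $w$ be given by Proposition \ref{EndProp}. Consider the family \eqref{Ansatz} on $\Sigma$, for $\zeta$ near $I_2$, with
\[
\kappa=0,\qquad E_\zeta=\chi(r/R_1)\left(w(\xi)-w^0(\xi)\right).
\]
Fix $R_0$ as in Lemma \ref{AnsatzLem}. As in \eqref{Exact}, the error of this family vanishes for $r<3R_1/4$. By Lemma \ref{AnsatzLem}, it is therefore uniformly small everywhere when $R_1$ is large.

We now define $X_\zeta$ along $F_i$. Within distance $R_1$ of a rescaled point of $K$, we take that point as the origin and use \eqref{Ansatz}, with $F$, $\nn$, $r$ and $w^0$ computed from $F_i$. The function $E_\zeta$ is transplanted from $\Sigma$ by the diffeomorphisms that realize the convergence. Everywhere else, we put
\begin{equation}
\label{Outer}
X_\zeta=F_i+w^0(\zeta\tau/2)\,\ee.
\end{equation}
For large $R_1$ and $i$, the two definitions agree where $4R_1/5\le r\le R_1$. Also $X_\zeta(\cdot,0)=F_i(\cdot,0)$, because $m$ and $\xi$ vanish at $\tau=0$.

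For fixed $R_1$, the maps $X_\zeta$ on $\{r\le R_1\}$ converge smoothly, as $i\to\infty$, to the family on $\Sigma$. For the remaining region, take $R_1\to\infty$, $i\to\infty$ and any sequence of points in it. By (A2), the flows subconverge to a model flow. If the points lie on the graph over $D_{2\rho}$, this model is a hyperplane and $w^0\to0$. In all cases, \eqref{Outer} converges to \eqref{ModelMap} with $m=c=0$.

Consequently, (a) and (b) hold with bounds that do not depend on $R_1$ or $i$, provided that $R_1$ is large and then $i$ is large. Moreover, the error can be made smaller than the corresponding $\eps_0$. So Lemma \ref{PertLem} applies, including part (ii).

Let $x\in D_\rho$, and let $F_i(p,2)$ be the point of the rescaled graph lying over $x$. There $\ee=\ee_{n+1}$, so (ii) gives, for real $\zeta$ near $0$,
\[
f\left(x,\sigma_ie^{-2+\zeta}\right)=f\left(x,\sigma_ie^{-2}\right)+\sqrt{\sigma_i}\left(w^0(p,2,\zeta)+v_\zeta(p,2)\right).
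\]
The right hand side is holomorphic near $I_2$, and is bounded by $1+\sup\abs{f}$ for large $i$. This contradicts the choice of $\sigma_i$.
\end{proof}

The other ingredient is the Gaussian decay used in Section 3 of \cite{W1}. It follows from the Carleman inequality of Escauriaza and Fern\'andez, \cite{EF}. Proofs are given in \cite{Ng} and \cite{W1}; see also Theorem 27 of \cite{DH}.

\begin{lem}
\label{DecayLem}
Let $u$ be smooth on $\bar D_\rho\times[0,s_0]$, with $u(\cdot,0)=0$ and
\[
\abs{\partial_su+a^{ij}\partial^2_{ij}u}\le C\left(\abs{u}+\abs{Du}\right),
\]
where $(a^{ij})$ is smooth and positive definite. Then there are $c>0$ and $C'>0$ such that $\abs{u}\le C'e^{-c/s}$ on $D_{\rho/2}\times(0,s_0]$.
\end{lem}

Combining the two, we obtain backward uniqueness across one singular time.

\begin{prop}
\label{OneTimeProp}
Let $\{M_s\}$ and $\{\tilde M_s\}$ be admissible. Suppose that, near some point, both flows are smooth up to $s=0$ and have the same nonempty slice at $s=0$. Then $M_s=\tilde M_s$ for all small $s>0$.
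\end{prop}

\begin{proof}
Near that point, write the flows as graphs of $f$ and $\tilde f$ over the same disk $D_{3\rho}$. Subtracting the two graphical flow equations, we see that $u=f-\tilde f$ satisfies the hypotheses of Lemma \ref{DecayLem}.

Fix $x\in D_{\rho/2}$. The map $z\mapsto z^{-4/\pi}$ sends a half-plane $\{\operatorname{Re}z\ge R\}$ into the sector \eqref{Sector}. By Proposition \ref{SectorProp},
\[
h(z)=u\left(x,(z+R)^{-4/\pi}\right)
\]
is bounded and holomorphic on $\{\operatorname{Re}z\ge0\}$. By Lemma \ref{DecayLem}, $\abs{h(z)}\le C'\exp(-cz^{4/\pi})$ for real $z>0$.

Let $\lambda>0$. Since $4/\pi>1$, the function $e^{\lambda z}h(z)$ is bounded on the positive real axis. It is also bounded on the imaginary axis, and has exponential type. By the Phragm\'en--Lindel\"of principle in each quadrant, it is bounded in the half-plane. It is then bounded by its supremum on the imaginary axis, that is,
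\[
\abs{h(z)}\le e^{-\lambda\operatorname{Re}z}\sup\abs{h}.
\]
Letting $\lambda\to\infty$ gives $h\equiv0$.

Thus $M_s$ and $\tilde M_s$ share an open piece for all small $s$. They are closed, connected and real analytic, so they coincide.
\end{proof}

It remains to pass through all the singular times. For this we return to the forward time $t$.

\begin{proof}[Proof of Theorem \ref{MainThm}]
We use the following known facts; see \cite{BK} for $n=2$, and \cite{Wh1} and \cite{HK} for mean convex flows. Each flow is a closed subset of space-time, and its slices have uniformly bounded area ratios. The singular set of each slice is compact and has zero $\Hn$-measure. At positive times, the slices are real analytic near their regular points.

Let $Z_t$ be the set of points that are regular for both flows at time $t$ and near which $M_t$ and $\tilde M_t$ coincide. Put $a(t)=\Hn(Z_t)$. By hypothesis, $a(t_0)>0$.

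First, we show that for $T\in(0,t_0]$,
\begin{equation}
\label{Left}
a(t)\ge a(T)\qquad\text{for all }t<T\text{ close to }T.
\end{equation}
On an interval $(T-\delta,T)$, both flows are smooth, satisfy \eqref{TypeI}, and have finitely many components. Each point of $Z_T$ is reached by one component of each flow. These two components are admissible by Lemma \ref{StructLem}, so they coincide for $t$ near $T$ by Proposition \ref{OneTimeProp}. Only finitely many pairs of components arise. Hence, for $t$ near $T$, $Z_t$ contains all the components of $M_t$ that reach $Z_T$. Their total area decreases in $t$, and its limit at $T$ is at least $a(T)$. This proves \eqref{Left}.

Next, we show that for $T\in(0,t_0)$,
\begin{equation}
\label{Right}
a(T)\ge\limsup_{t\downarrow T}a(t).
\end{equation}
Given $\eps>0$, cover the singular sets of $M_T$ and $\tilde M_T$ by finitely many open balls whose radii satisfy $\sum r_j^n<\eps$. Let $V$ be their union. The area ratio bound gives $\Hn(M_t\cap V)\le C\eps$ for all $t$.

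Let $x\in M_T\setminus V$. If $x\in Z_T$, choose a ball about $x$ whose closure meets $M_T$ only in $Z_T$. If $x\notin Z_T$, there is a ball about $x$ that misses $Z_t$ for all $t$ near $T$. This is clear when $x\notin\tilde M_T$. Otherwise, in a small ball, both flows consist of connected analytic graphs. These differ at time $T$, hence at all nearby times, and so they share no open piece.

Finitely many of these balls, together with $V$, cover $M_t$ for $t$ near $T$. In the balls centered on $Z_T$, the slices $M_t$ converge smoothly to $M_T$. Therefore $\limsup_{t\downarrow T}a(t)\le a(T)+C\eps$, and \eqref{Right} follows.

Let $t_*$ be the infimum of those $t>0$ for which $a\ge a(t_0)$ on $[t,t_0]$. By \eqref{Left}, $t_*<t_0$. If $t_*>0$, then \eqref{Right} gives $a(t_*)\ge a(t_0)$, and \eqref{Left} contradicts the definition of $t_*$. Hence $a(t)>0$ for all $t\in(0,t_0]$.

For small $t>0$, the hypersurfaces $M_t$ and $\tilde M_t$ are closed, connected and real analytic, and they share an open piece. So they are equal. Letting $t\to0$, we conclude that $M_0=\tilde M_0$.
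\end{proof}

\begin{thebibliography}{DHS}

\bibitem[Am]{Am} H. Amann, \emph{Cauchy problems for parabolic equations in Sobolev--Slobodeckii and H\"older spaces on uniformly regular Riemannian manifolds}, J. Evol. Equ. 17 (2017), 51--100.

\bibitem[An]{An} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Ed. Sect. A 115 (1990), 91--107.

\bibitem[AV]{AV} S. Angenent and J. J. L. Vel\'azquez, \emph{Degenerate neckpinches in mean curvature flow}, J. Reine Angew. Math. 482 (1997), 15--66.

\bibitem[BK]{BK} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem[CHH]{CHH} K. Choi, R. Haslhofer and O. Hershkovits, \emph{Ancient low-entropy flows, mean-convex neighborhoods, and uniqueness}, Acta Math. 228 (2022), 217--301.

\bibitem[DH]{DH} J. M. Daniels-Holgate and O. Hershkovits, \emph{Backwards uniqueness for mean curvature flow with asymptotically conical singularities}, arXiv:2507.16805.

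\bibitem[DHS]{DHS} J. M. Daniels-Holgate, O. Hershkovits and G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.

\bibitem[EF]{EF} L. Escauriaza and F. J. Fern\'andez, \emph{Unique continuation for parabolic operators}, Ark. Mat. 41 (2003), 35--60.

\bibitem[ESS]{ESS} L. Escauriaza, G. Seregin and V. \v{S}ver\'ak, \emph{Backward uniqueness for parabolic equations}, Arch. Ration. Mech. Anal. 169 (2003), 147--157.

\bibitem[HK]{HK} R. Haslhofer and B. Kleiner, \emph{Mean curvature flow of mean convex hypersurfaces}, Comm. Pure Appl. Math. 70 (2017), 511--546.

\bibitem[HW]{HW} O. Hershkovits and B. White, \emph{Nonfattening of mean curvature flow at singularities of mean convex type}, Comm. Pure Appl. Math. 73 (2020), 558--580.

\bibitem[Hu]{Hu} H. Huang, \emph{Backwards uniqueness of the mean curvature flow}, Geom. Dedicata 203 (2019), 67--71.

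\bibitem[Ly]{Ly} S. Lynch, \emph{Uniqueness of convex ancient solutions to hypersurface flows}, J. Reine Angew. Math. 788 (2022), 189--217.

\bibitem[Ma]{Ma} K. Masuda, \emph{Analytic solutions of some nonlinear diffusion equations}, Math. Z. 187 (1984), 61--73.

\bibitem[Ng]{Ng} T. A. Nguyen, \emph{On a question of Landis and Oleinik}, Trans. Amer. Math. Soc. 362 (2010), 2875--2899.

\bibitem[Si]{Si} B. Simon, \emph{The definition of molecular resonance curves by the method of exterior complex scaling}, Phys. Lett. A 71 (1979), 211--214.

\bibitem[SX]{SX} A. Sun and J. Xue, \emph{Mean curvature flows with cylindrical singularities I: the normal forms and nondegeneracy}, arXiv:2210.00419.

\bibitem[W1]{W1} L. Wang, \emph{Uniqueness of self-similar shrinkers with asymptotically conical ends}, J. Amer. Math. Soc. 27 (2014), 613--638.

\bibitem[W2]{W2} L. Wang, \emph{Uniqueness of self-similar shrinkers with asymptotically cylindrical ends}, J. Reine Angew. Math. 715 (2016), 207--230.

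\bibitem[Wh1]{Wh1} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000), 665--695.

\bibitem[Wh2]{Wh2} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003), 123--138.

\bibitem[Yo]{Yo} K. Yosida, \emph{An abstract analyticity in time for solutions of a diffusion equation}, Proc. Japan Acad. 35 (1959), 109--113.

\end{thebibliography}

\end{document}
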